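# Fourier decay of equilibrium states on hyperbolic attractors without bunching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be a hyperbolic attractor of a $C^\infty$ diffeomorphism, in any dimension, with one-dimensional unstable bundle. We prove that every equilibrium state has polynomial Fourier decay in the unstable direction, unless the temporal distance function of the unstable Jacobian vanishes identically. No bunching, conformality or volume condition is needed. For codimension one Anosov diffeomorphisms this gives a necessary and sufficient condition for decay.

## 1. Introduction

Throughout, $f$ is a $C^\infty$ diffeomorphism of a manifold of dimension $1+d$. The set $\Lambda$ is a basic set, that is, a compact, transitive, locally maximal hyperbolic set, and $\dim E^u=1$. Equilibrium states are those of Hölder potentials.

Put $\lambda(p)=\|Df|_{E^u_p}\|$ and $\tau=\log\lambda$. For nearby $p,q\in\Lambda$, let $[p,q]=W^s_{loc}(p)\cap W^u_{loc}(q)$ and
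$$\Delta(p,q)=\sum_{j\in\mathbb Z}\Big(\tau(f^jp)+\tau(f^jq)-\tau(f^j[p,q])-\tau(f^j[q,p])\Big).$$

A measure $\mu$ on $\Lambda$ has **unstable Fourier decay** if for each $\alpha\in(0,1)$ there is $\rho>0$ such that
$$\Big|\int e^{i\xi\phi}\chi\,d\mu\Big|\le C|\xi|^{-\rho}+\int_{\{|\partial_u\phi|\le|\xi|^{-\rho}\}}|\chi|\,d\mu\qquad(|\xi|\ge1)\tag{1}$$
for all real $\phi\in C^{1+\alpha}$ and all $\chi\in C^\alpha$. The constant $C$ may depend on $\phi,\chi$ only through a bound on their norms. If $\partial_u\phi\ne0$ on $\Lambda\cap\operatorname{supp}\chi$, the last term vanishes for large $\xi$.

### Previous results

Leclerc [L1] proved polynomial decay in the unstable direction for $C^{2+\alpha}$ attractors under two hypotheses:

* **(NL)** the unstable Lyapunov exponents of periodic orbits span an infinite-dimensional space over $\mathbb Q$;
* **(B)** $\lambda(p)\,\|Df|_{E^s_p}\|<1$ on $\Lambda$.

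Condition (B) excludes all Anosov diffeomorphisms, and [L1] raises the problem of removing it. Without (B), the quotient of $f$ by the stable lamination is in general only $C^{1+\alpha}$. The theory for $C^2$ expanding maps [SS, ARW, BS] then does not apply.

Later work [L2, L3, LPS] reduces Fourier decay to a *quantitative nonlinearity* estimate for pairs of nearby points:
$$\mu\otimes\mu\{|\Delta|\le\sigma\}\le C\sigma^\gamma.\tag{QNL}$$
Adapting the method of Tsujii and Zhang [TZ], Leclerc [L3] verified (QNL) for $C^\infty$ area-preserving surface diffeomorphisms for which $E^s$ or $E^u$ is not $C^2$. That paper also covers some non-area-preserving cases. Leclerc and Ren [LR] proved decay in all directions for two-dimensional real-analytic skew products over expanding circle maps. There the quotient map is smooth by construction.

### New results

**Theorem A.** *Let $\Lambda$ be an attractor. Suppose that there is no neighbourhood of the diagonal on which $\Delta$ vanishes identically. Then every equilibrium state on $\Lambda$ has unstable Fourier decay.*

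*The hypothesis holds whenever the unstable multipliers of the periodic orbits do not lie in a finitely generated subgroup of $\mathbb R^\times$. In particular, (NL) alone suffices.*

For a general basic set, say that $\Delta$ has **finite order** if there is $K$ such that
$$\sup\{|\Delta(p,q)|:d(p,q)\le r\}\ge r^K\quad\text{for all small }r.$$
This asks for only one good pair of points at each scale.

**Theorem B.** *If $\Delta$ has finite order on a basic set, then every equilibrium state satisfies (QNL), in the form of Proposition 5, and has unstable Fourier decay.*

Conversely, (QNL) forces finite order, because pairs at distance at most $r$ have $\mu\otimes\mu$-measure at least $cr^{1+d}$. So Theorem B determines exactly when (QNL) holds.

**Corollary C.** *Let $f$ be an Anosov diffeomorphism of a closed connected manifold, with $\dim E^u=1$.*

1. *If two periodic orbits have different unstable Lyapunov exponents, then every equilibrium state has unstable Fourier decay.*
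2. *Otherwise, let $\mu$ be any equilibrium state other than the measure of maximal entropy. Then there are $\phi,\chi\in C^\infty$, with $\partial_u\phi\neq0$ on $\operatorname{supp}\chi$, such that $\int e^{i\xi\phi}\chi\,d\mu\not\to0$.*

**Corollary D.** *Every equilibrium state satisfies $|\widehat\mu(\xi)|\le C|\xi|^{-\rho}$, in all directions, in each of the following cases.*

1. *$f$ is an Anosov diffeomorphism of $\mathbb T^2$, and neither its stable nor its unstable periodic exponents are all equal.*
2. *$f$ is real-analytic, and $\Lambda\subset\mathbb R^{1+d}$ is a mixing attractor as in Theorem A that lies in no affine hyperplane.*

We use $C^\infty$ smoothness, as does [L3], and make no claim about non-bunched $C^{2+\alpha}$ maps. The exponent $\rho$ is not explicit.

### Method

Section 3 shows that finite order somewhere implies finite order everywhere. We expand holonomies in terms of jets of stable leaves, which are higher-order analogues of the templates of [TZ]. A minimal-rank argument replaces normal forms.

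Section 4 upgrades this to (QNL). It represents $\Delta$, up to a bounded factor, by a linear functional on an anisotropic Sobolev space of the kind used in [BT, FRS]. These two sections contain the new arguments.

Section 5 derives (1) from (QNL). It follows Bourgain–Dyatlov [BD] and Leclerc [L2, L3], and is included for completeness.

## 2. Preliminaries

We use standard hyperbolic theory and thermodynamic formalism [Bo]. The constants $C,c>0$ and $\vartheta\in(0,1)$ may change from line to line.

The function $\Delta$ is $f$-invariant and does not change when $f$ is replaced by an iterate. To prove Theorem B, we may therefore assume that $\Lambda$ is mixing, $\lambda\ge10$ and $\|Df|_{E^s}\|\le1/10$. We multiply the metric by a large constant, so that sets of diameter $100$ are well within the range of the local theory.

A *rectangle* $R$ is a quadruple $p,q,[p,q],[q,p]$, and we write $\Delta(R)=\Delta(p,q)$. This function is Hölder, vanishes on degenerate rectangles, and is additive under subdivision.

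**Affine structures.** Along $W^u_{loc}(p)$ there is a tangent vector field $X_p$, and along $W^s_{loc}(p)$ there is a conormal field $\theta_p$, with
$$|X_p(p)|=|\theta_p(X_p)(p)|=1,\qquad f_*X_p=\pm\lambda(p)X_{fp},\qquad f^*\theta_{fp}=\pm\lambda(p)\theta_p.$$
They are obtained by multiplying unit fields by the usual convergent products of ratios of Jacobians. They are smooth along their leaves. Up to sign, they depend continuously on $p$ in the $C^\infty$ topology. Moving $p$ along the relevant leaf multiplies them by constants.

Let $\gamma_p$ be the integral curve of $X_p$ through $p$. Then $f\gamma_p(t)=\gamma_{fp}(\pm\lambda(p)t)$, and any two such parametrizations of a leaf differ by an affine map.

Put $m_p=(\gamma_p)_*dt$. Let $\delta_p=\delta\circ G$, where $\delta$ is the Dirac function, $G$ vanishes on $W^s_{loc}(p)$, and $dG=\theta_p$ there. Then $\langle m_q,\delta_p\rangle=1/|\theta_p(X_q)|$, evaluated at $o=[p,q]$. Equivariance gives
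$$\log|\theta_p(X_q)(o)|=\sum_{j\ge0}\big(\tau(f^jo)-\tau(f^jp)\big)+\sum_{j<0}\big(\tau(f^jo)-\tau(f^jq)\big).$$
Hence
$$\frac{\langle m_p,\delta_p\rangle\langle m_q,\delta_q\rangle}{\langle m_q,\delta_p\rangle\langle m_p,\delta_q\rangle}=e^{-\Delta(p,q)}.\tag{2}$$
The left side does not depend on the normalizations.

**Density of unstable leaves.** Uniformly in $p$ and $j\geq 0$,
$$f^j\big(\Lambda\cap\gamma_p[-\tfrac12,\tfrac12]\big)\ \text{ is }C2^{-j}\text{-dense in }\Lambda.\tag{3}$$
Indeed, by mixing and local product structure, a fixed iterate $f^{j_0}$ of the set in parentheses meets every local stable manifold. To approximate $q$, intersect it with $W^s_{loc}(f^{j_0-j}q)$ and iterate.

## 3. Finite order holds everywhere

**Proposition 1.** *If $\Delta$ has finite order, there is $C$ such that, for all small $r$, every ball $B(q,r)$ with $q\in\Lambda$ contains a rectangle $R$ with $|\Delta(R)|\ge r^C$.*

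### 3.1. Charts and interpolation

Fix a $C^\infty$-compact family of charts $\Phi(t,z)$, with $t\in\mathbb R$, $z\in\mathbb R^d$ and $|t|,|z|\le4$, satisfying $\Phi(t,0)=\gamma_p(\pm t)$. We require at least one chart at each $p\in\Lambda$. Put
$$Z=Z_\Phi=\{t:\Phi(t,0)\in\Lambda\}.$$

By (3), $Z$ meets $\{c\le|t|\le1\}$. Rescaling by the dynamics, $Z$ meets $\{ch\le|t-t_0|\le h\}$ for all $t_0\in Z\cap[-1,1]$ and $0<h\le1$. So an interval of radius $h$ centred at $t_0$ contains $m$ points of $Z$ that are $c_mh$-separated.

Lagrange interpolation at these points gives the following. If $J\subset I\subset[-1,1]$ are intervals, $J$ is centred in $Z$, and $P$ is a smooth vector-valued function, then
$$\max_{i\le m}|I|^i\sup_I|P^{(i)}|\le C_m\Big(\big(|I|/|J|\big)^m\sup_{J\cap Z}|P|+|I|^m\sup_I|P^{(m)}|\Big).\tag{4}$$

### 3.2. A linear encoding of stable jets

Fix an integer $k$. Let $\mathcal G$ be the set of smooth germs $G$ at $0\in\mathbb R\times\mathbb R^d$ with $G(0)=0$ and $\partial_tG(0)\ne0$. Consider germs of distributions
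$$u(\varphi)=\int\sum_{|\mathbf i|\le k}g_{\mathbf i}(t)\,\partial_z^{\mathbf i}\varphi(t,0)\,dt,\qquad g_{\mathbf i}\in C^\infty.\tag{5}$$
For $G\in\mathcal G$, each $\partial_z^{\mathbf i}(\delta\circ G)(\cdot,0)$ is a distribution of order at most $k$ supported at $t=0$. So $u[G]:=u(\delta\circ G)$ is well defined. It depends linearly on the $k$-jets of the $g_{\mathbf i}$ and smoothly on a finite jet of $G$. The functions $G\mapsto u[G]$ therefore form a finite-dimensional space $E$. Put $V=E^*$.

Let $\Psi$ be a germ of diffeomorphism fixing $0$ and preserving the $t$-axis. It preserves the class (5), and $u[G\circ\Psi]=(\Psi_*u)[G]$. Thus $\Psi$ acts linearly and invertibly on $E$ and $V$. Evaluating at finitely many germs $G$ shows that its matrix depends smoothly on a finite jet of $\Psi$.

For $t\in Z_\Phi$, let $G_t$ be a defining function, in the chart, of the stable leaf through $\Phi(t,0)$. Choose it so that $dG_t$ is a constant multiple of $\theta_{\Phi(t,0)}$ along the leaf, with derivative $1$ along the axis at $(t,0)$. Let $S(t)=S_\Phi(t)\in V$ be evaluation at $G_t$, translated to the origin.

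The vector $S_\Phi(t)$ is bounded and jointly continuous in $(\Phi,t)$. The element of $E$ defined by $u=dt$ takes the value $1$ on it, so $S\ne0$.

Suppose that $\Psi=\Phi'^{-1}f^i\Phi$, with $i\in\{0,1\}$, maps $(t,0)$ to $(at+b,0)$ on an interval. Equivariance of $\theta$ gives $\delta\circ G_t=|a|\,\delta\circ G'_{at+b}\circ\Psi$. Hence
$$S_{\Phi'}(at+b)=A(t)S_\Phi(t)\qquad(t\in Z_\Phi).\tag{6}$$
Here $A(t)\in GL(V)$ is built from the germ of $\Psi$ at $(t,0)$. So $A$ is defined and smooth on the whole interval, and $A^{\pm1}$ are uniformly bounded in every $C^m$.

**Lemma 2.** *In a chart, let $m'$ be the measure $\varrho(t)dt$ on a graph $z=z(t)$ over $[-2,2]$. Assume $\|\varrho\|_{C^i}\le C_i$ and $\|z\|_{C^i}\le C_i\eta$ for all $i$, with $\eta$ small. Then there is $g:[-1,1]\to E$, uniformly bounded in every $C^i$, such that*
$$\langle m',\delta\circ G_t\rangle=\langle g(t),S(t)\rangle+O(\eta^k)\qquad(t\in Z\cap[-1,1]).$$

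*Proof.* By the implicit function theorem, the function
$$s\mapsto\int\varrho(v)\,\delta\big(G_t(v,sz(v)/\eta)\big)\,dv$$
is smooth near $0$, with uniform bounds. Its Taylor polynomial of degree $k$, evaluated at $s=\eta$, is $u(\delta\circ G_t)$. Here $u$ is given by (5) with $g_{\mathbf i}=\varrho z^{\mathbf i}/\mathbf i!$. Let $g(t)\in E$ be defined by the jets of these coefficients at $t$. ∎

### 3.3. Minimal rank

An *$i$-field* is a smooth map from an interval in a chart to $\bigwedge^iV$ whose values are decomposable, possibly zero.

Using (6), we push fields forward along an orbit, in charts centred on that orbit. An $i$-field $P_0$ on $[-1,1]$ gives $i$-fields
$$P_j(t)=A_j(t)P_0(t/\lambda_j),\qquad|t|\le1,\quad|\lambda_j|\ge2^j.$$
There is $L\ge2$, valid for all exterior powers and independent of $m$, such that
$$\|A_j(t)^{\pm1}\|\le L^j,\qquad\|A_j\|_{C^m}\le C_mL^j.\tag{7}$$
For the second bound, note that $A_j$ is a product of $j$ one-step matrices whose arguments contract geometrically. In each term of its $m$-th derivative, at most $m$ factors are differentiated.

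Let $l$ be the least integer with the following property: in some chart, on some open interval meeting $Z$, there is a nowhere vanishing $l$-field $F$ with $S\wedge F=0$ on $Z$. We have $1\le l\le\dim V$. Fix such an $F$.

Minimality of $l$ has a quantitative consequence on every leaf.

**Lemma 3.** *There is $C_0$ with the following property. For every sequence $(B_i)_{i\ge0}$ there is $h_0>0$ such that the following holds in every chart. Let $h<h_0$, $t_0\in Z$ and $J=[t_0-h,t_0+h]\subset[-1,1]$. Let $P$ be an $(l-1)$-field on $J$ with $|P(t_0)|\ge h$ and $|P^{(i)}|\le B_ih^{-i}$ for all $i$. Then*
$$\sup_{J\cap Z}|S\wedge P|\ge h^{C_0}.$$

It matters that $C_0$ does not depend on $(B_i)$.

*Proof.* For a field $Q$ on $[-1,1]$, write
$$|Q|_*=\sup_{Z\cap[-1/2,1/2]}|Q|,\qquad N_m(Q)=\sup_{[-1,1]}|Q^{(m)}|.$$

*Step 1: compactness.* Consider a family of $(l-1)$-fields $Q$, in arbitrary charts, that is bounded in every $C^m$ and has $|Q|_*=1$. We claim that
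$$\sup_{Z\cap[-1,1]}|S\wedge Q|\ge c>0\tag{8}$$
on this family.

If not, take a sequence along which the supremum tends to $0$, and pass to a limit $(\Phi,Q)$. Then $Q$ is an $(l-1)$-field, and it is nonzero at some point of $Z_\Phi\cap[-\frac12,\frac12]$. By local product structure, every point of $Z_\Phi\cap(-1,1)$ is a limit of points of the approximating sets $Z$. So $S\wedge Q=0$ on $Z_\Phi\cap(-1,1)$. This contradicts the minimality of $l$.

*Step 2: some iterate of $P$ lies in such a family.* Recentre the chart at $t_0$, and multiply $P$ by a bump function at scale $h$. This gives a field $P_0$ on $[-1,1]$ with $|P_0(0)|\ge ch$ and $N_m(P_0)\le C_mh^{-m}$. Let $P_j$ be its pushforwards.

By (7), and by (4) on the preimage of $[-1,1]$,
$$N_m(P_{j+i})\le C_mL^i\big(|P_j|_*+2^{-mi}N_m(P_j)\big)\qquad(i\ge1).$$
For each large $m$, choose $i$ with $C_mL^i2^{-mi}\le2^{-mi/2}$ and iterate. This gives
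$$N_m(P_j)\le C_m\Big(2^{-mj/2}h^{-m}+\sum_{i<j}2^{-m(j-i)/2}|P_i|_*\Big).\tag{9}$$

Put $n=\lceil8\log_2(1/h)\rceil$, and let $j\in[0,n]$ maximize $L^{8j}|P_j|_*$. For small $h$ we have $|P_n|_*\ge chL^{-n}\ge L^{-2n}$, and always $|P_i|_*\le CL^i$. Therefore
$$j\ge n/2,\qquad|P_j|_*\ge L^{-2n},\qquad|P_i|_*\le L^{8(j-i)}|P_j|_*\quad(i\le j).$$
Also $2^{-mj/2}h^{-m}\le2^{-mn/8}$. So (9) gives $N_m(P_j)\le C_m|P_j|_*$ for all large $m$.

By (4), the fields $P_j/|P_j|_*$ are bounded in every $C^m$, with bounds depending only on $(B_i)$. Apply (8) and pull back by (6) and (7):
$$\sup_{J\cap Z}|S\wedge P|\ge cL^{-j}|P_j|_*\ge cL^{-3n}.$$
So $C_0=24\log_2L+1$ works. ∎

### 3.4. Proof of Proposition 1

Fix a small $\varepsilon_*>0$. Let $D_N$ be the supremum of $|\Delta(R)|$ over rectangles with $\operatorname{diam}f^iR\le\varepsilon_*$ for $0\le i\le N$. Finite order gives a lower bound on $D_N$, and Hölder continuity at time $\lfloor N/2\rfloor$ gives an upper bound:
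$$e^{-KN}\le D_N\le C\vartheta^N\qquad(N\text{ large}).$$
We fix this $\vartheta$ and take $K\ge\log(1/\vartheta)$.

We choose constants in the following order.

1. Choose $k$ with $2^{-k/2}\le e^{-K-2}$. This determines $V,L,l,F$ and $C_0$.
2. Choose $\varepsilon\in(0,\frac12)$ with $(\max\lambda)^{\varepsilon C_0}\le e^{1/2}$.
3. Choose $m$ with $2^{-\varepsilon m}<e^{-K-1}L^{-2}$.
4. Choose $M$ large, and finally $r$ small.

Put $N_0=\lceil M\log(1/r)\rceil$, and let $N\ge N_0$ maximize $\vartheta^{-N/2}D_N$. Then
$$N\le CN_0,\qquad D_{N+j}\le\vartheta^{j/2}D_N\quad(j\ge0).\tag{10}$$

*Step 1: choice of a base leaf.* Take a rectangle $R$ in the definition of $D_N$ with $|\Delta(R)|\ge D_N/2$. By (3), a fixed iterate of the arc carrying $F$ contains an unstable plaque $W$ of radius $4$ centred within $\varepsilon_*$ of $R$. Thus $W$ carries a pushforward of $F$, with uniform bounds.

Extend the stable sides of $R$ to meet $W$. By additivity, one of the two unstable leaves of $R$, say $W'$, forms with $W$ and these stable sides a rectangle $R'$ with $|\Delta(R')|\ge D_N/4$. Let $p,p'$ be its corners on $W$. Its iterates up to time $N$ have diameter at most $C\varepsilon_*$.

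Put $n=N-\lfloor\varepsilon N\rfloor$ and work in a chart at $f^np$. Set
$$h=\prod_{i=n}^{N-1}\lambda(f^ip)^{-1},\qquad I=[-h,h].$$
The coordinate $t'$ of $f^np'$ satisfies $|t'|\le h/2$. Our choices give
$$h^{C_0}\ge e^{-N/2},\qquad h^m\le e^{-(K+1)N}L^{-2N}.\tag{11}$$

Let $m'$ be the affine measure on the nearby plaque of $f^nW'$. Put $H(t)=\langle m',\delta\circ G_t\rangle$, normalized so that $H(0)=1$. Then $H\asymp1$. By (2), $|\log H(t_1)-\log H(t_2)|$ equals $|\Delta|$ of the rectangle between $f^nW$ and $f^nW'$ with corners $t_1,t_2\in Z$. In particular,
$$|H(0)-H(t')|\ge cD_N.$$

Suppose $t_1,t_2\in Z\cap I$ and $|t_1-t_2|\le c'h$. Pulled back to time $0$, the corresponding rectangle has iterates of diameter at most $\varepsilon_*$ from time $O(1)$ to time $N+j$, where $j\to\infty$ as $c'\to0$. By (10), $|H(t_1)-H(t_2)|$ is then an arbitrarily small multiple of $D_N$ if $c'$ is small enough.

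Fix such a $c'$. For every real number $H_*$ there is then an interval $I'\subset I$ of radius $c'h$, centred at $0$ or $t'$, such that
$$|H-H_*|\ge ce^{-KN}\quad\text{on }I'\cap Z.\tag{12}$$

*Step 2: aiming at the ball.* By (3), there are $t_*\in Z\cap[-h/2,h/2]$ and $j\le C\log(1/r)$ such that $f^{N-n+j}$ sends the point $t_*$ into $B(q,r/4)$.

Let $J$ be the interval centred at $t_*$ with radius $h'=hr^{C_1}$, where $C_1$ is a large constant depending only on $f$. Every rectangle between $f^nW$ and $f^nW'$ with corners in $J\cap Z$ is mapped by $f^{N-n+j}$ into $B(q,r)$. Indeed, its unstable sides are short by the choice of $C_1$, and its stable sides have length $O(2^{-N})$.

Put $H_*=H(t_*)$. Since $N\le C\log(1/r)$, it suffices to prove
$$\sup_{J\cap Z}|H-H_*|\ge ce^{-(K+1)N}.\tag{13}$$

*Step 3: passing from $I'$ to $J$.* The graph transform shows that the plaque of $f^nW'$ is a graph of $C^0$ size $O(9^{-n})$. All its derivatives are uniformly bounded, so by interpolation its $C^i$ size is $O_i(2^{-n})$. Apply Lemma 2, absorbing the constant $H_*$ into $g$:
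$$H(t)-H_*=\langle g(t),S(t)\rangle+O(e^{-(K+2)N}).\tag{14}$$

Write $F$ again for its pushforward to this chart. By (7), $|F|\ge cL^{-N}$ and $|F^{(i)}|\le C_iL^N$. Let
$$P=\iota_gF$$
be the contraction of $F$ with $g$. A contraction of a decomposable multivector is decomposable, so $P$ is an $(l-1)$-field. It satisfies $|P^{(i)}|\le C_iL^N$. Contracting the identity $S\wedge F=0$ with $g$ gives
$$S\wedge P=\langle g,S\rangle F\quad\text{on }Z.\tag{15}$$

Write $\|\cdot\|$ for the supremum on $I$. By (4) and (11), $\sup_{I'\cap Z}|F|\ge c\|F\|$. Hence (12), (14) and (15) give
$$\|P\|\ge ce^{-KN}\|F\|\ge ce^{-KN}L^{-N}.\tag{16}$$

By (11) and (16), $h^i\|P^{(i)}\|\le C_ie^{-N}\|P\|$ for all $i\ge m$. Inequality (4) now has two consequences.

* We have $\|P^{(i)}\|\le B_ih^{-i}\|P\|$ for all $i$, with $B_i$ independent of $r$ and $q$.
* Some $t_0\in Z$ with $|t_0-t_*|\le h'/2$ satisfies $|P(t_0)|\ge cr^{C_1m}\|P\|$.

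Since $h'\le2^{1-\varepsilon N}$, we have $cr^{C_1m}\ge h'$ when $M$ is large and $r$ is small. So Lemma 3 applies to $P/\|P\|$ on the interval of radius $h'/2$ about $t_0$. Taking also $M\ge2C_0C_1$, we obtain
$$\sup_{J\cap Z}|S\wedge P|\ge(h'/2)^{C_0}\|P\|\ge ce^{-N}\|P\|\ge ce^{-(K+1)N}\|F\|.$$
By (15) and (14), this proves (13). ∎

## 4. The sublevel estimate

Fix a sufficiently fine Markov partition $(R_a)$, with coding $\pi:\Sigma\to\Lambda$. We lift $\Delta$ and the equilibrium state $\mu$ to $\Sigma$. The Gibbs property gives $\mu[vw]\asymp\mu[v]\mu[w]$ whenever the word $vw$ is admissible.

**Lemma 4.** *For $n\geq1$, the image under $\pi$ of any cylinder $[\omega_{-n}\dots\omega_n]$ contains a ball of $\Lambda$ of radius $c^n$.*

*Proof.* Fix an interior point $o_a$ of each $R_a$, together with a code for it. Let $p$ be coded by the past of $o_{\omega_{-n}}$, followed by the given word, followed by the future of $o_{\omega_n}$.

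Let $q\in\Lambda$ with $d(p,q)\le c^n$. Then $[f^nq,o_{\omega_n}]$ is close to $o_{\omega_n}$, so it lies in $R_{\omega_n}$. Likewise $[o_{\omega_{-n}},f^{-n}q]\in R_{\omega_{-n}}$. Concatenate the past of the second point, the given word, and the future of the first point. The resulting orbit shadows that of $q$, so it equals that orbit by expansivity. ∎

**Proposition 5.** *If $\Delta$ has finite order, there are $C>0$ and $\gamma\in(0,1)$ such that, for all $\omega'\in\Sigma$ and $\sigma>0$,*
$$\mu\{\omega:\omega_0=\omega_0',\ |\Delta(\omega,\omega')|\le\sigma\}\le C\sigma^\gamma.$$

*Proof.* All constants are uniform in $\omega'$. By (2), the alternating sum of $\Delta(\cdot,\omega')$ over the corners of a rectangle is $\Delta$ of that rectangle. Proposition 1 and Lemma 4 therefore give
$$\sup_{[\omega_{-n}\dots\omega_n]}|\Delta(\cdot,\omega')|\ge ce^{-Cn}\tag{17}$$
for every cylinder with $\omega_0=\omega_0'$.

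*Step 1: linear operators.* For each symbol $a$, take a rescaled exponential chart centred in $R_a$, with axes $E^u$ and $E^s$. Choose the scale small and the partition finer still. Then the $R_a$ are tiny in their charts, and local invariant manifolds are $C^1$-close to the axes. On a large ball, each transition $f_{ab}$ is $C^1$-close to a block-diagonal linear map.

Fix a smooth cutoff $\chi_0$, supported in the unit ball and equal to $1$ on the ball of radius $\frac12$.

A past $y=(y_i)_{i\le0}$ determines an unstable plaque with measure $m_y$. A future $x=(x_i)_{i\ge0}$ determines a stable plaque with $\delta_x$. We normalize both continuously. Using the charts of $y_0$ and $x_0$, which may differ, define
$$U_{y,x}=(\chi_0m_y)\otimes(\chi_0\delta_x).$$
This is a distribution on $\mathbb R^{2+2d}$. In coordinates $(t_1,z_1,t_2,z_2)$, it is a smooth compactly supported density on a graph of small slope over the variables $(t_1,z_2)$.

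Let $\hat y$ be $y$ with its last symbol deleted, and let $\hat x$ be $x$ with its first symbol deleted. Put $\mathcal F=f_{y_{-1}y_0}\times f_{x_0x_1}^{-1}$. Let
$$\mathcal Lu=w\cdot(u\circ\mathcal F^{-1}),$$
where $w$ is $\chi_0\otimes\chi_0$ times the Jacobian needed to push forward measures in the first factor. There are finitely many such operators.

The map $\mathcal F^{-1}$ sends the support of $U_{y,x}$ into the region where the cutoffs equal $1$. Equivariance of $X$ and $\theta$ thus gives
$$\mathcal LU_{\hat y,\hat x}=c_{y,x}U_{y,x},\qquad c_{y,x}\asymp1.\tag{18}$$

*Step 2: a Hilbert space.* Split covectors as $\xi=(\xi_+,\xi_-)$, with $\xi_+$ dual to $(t_1,z_2)$. Let $\psi$ be a smooth function with values in $[0,1]$ that is homogeneous of degree $0$ for $|\xi|\ge1$. In that region, we require $\psi=0$ if $|\xi_+|\le|\xi_-|/4$ and $\psi=1$ if $|\xi_+|\ge|\xi_-|/2$. Put $\Pi=\psi(D)$. For $s>1+d$, define $\mathcal H$ by the norm
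$$\|u\|^2=\|\Pi u\|_{H^s}^2+\|u\|_{H^{-s}}^2.$$

By non-stationary phase, the Fourier transforms of the $U_{y,x}$ are bounded and uniformly rapidly decreasing on $\operatorname{supp}\psi$. By dominated convergence, $(y,x)\mapsto U_{y,x}\in\mathcal H$ is continuous.

We claim that, with $C$ independent of $s$,
$$u_j\rightharpoonup0,\quad\|u_j\|\le1\quad\Longrightarrow\quad\limsup_j\|\mathcal Lu_j\|\le\varkappa:=C2^{-s}.\tag{19}$$
Write $\xi'=(D\mathcal F)^{-T}\xi$. For the block-diagonal model, $|\xi_+'|\le|\xi_+|/10$ and $|\xi_-'|\ge10|\xi_-|$. So for $\mathcal F$ itself and large $\xi$:

* if $\xi\in\operatorname{supp}(1-\psi)$, then $|\xi'|\ge2|\xi|$ and $|\xi_+'|\le|\xi_-'|/8$;
* if $\xi'\in\operatorname{supp}\psi$, then $|\xi'|\le|\xi|/2$.

By the first property and non-stationary phase, $\Pi\mathcal L(1-\Pi):H^{-s}\to H^s$ is compact. By Rellich's theorem, $\mathcal L\Pi:\mathcal H\to H^{-s}$ is compact.

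It remains to bound $\Pi\mathcal L$ on $H^s$ and $\mathcal L(1-\Pi)$ on $H^{-s}$. Conjugate them to $L^2$ by $\langle D\rangle^{\pm s}$. Modulo compact operators, each is then composition with $\mathcal F^{-1}$ followed by a compactly supported pseudodifferential operator of order $0$. The principal symbols are
$$w\,\psi(\xi')(|\xi'|/|\xi|)^s\qquad\text{and}\qquad w\,(1-\psi(\xi))(|\xi|/|\xi'|)^s.$$
Both are at most $2^{-s}\sup|w|$ in absolute value. The essential norm on $L^2$ of such a pseudodifferential operator is at most the supremum of its principal symbol. This proves (19).

*Step 3: a dichotomy for functionals.* For each pair of symbols, let $\mathcal X\subset\mathcal H$ be the closed span of the $U_{y,x}$ having these symbols as $(y_0,x_0)$. By (18), each $\mathcal L$ maps one such space $\mathcal X'$ into another, $\mathcal X$.

There is $\epsilon>0$ such that, for every such $\mathcal L$ and every $\beta\in\mathcal X^*$,
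$$\sup_{y,x}|\beta(U_{y,x})|\le\epsilon\|\beta\|\quad\Longrightarrow\quad\|\beta\circ\mathcal L\|_{\mathcal X'^*}\le3\varkappa\|\beta\|.\tag{20}$$
Otherwise there are unit functionals $\beta_j$ tending to $0$ on every $U_{y,x}$, and unit vectors $u_j\in\mathcal X'$ with $|\beta_j(\mathcal Lu_j)|>3\varkappa$. Then $\beta_j\to0$ pointwise on $\mathcal X$. Pass to a subsequence with $u_j\rightharpoonup u$. We get $\beta_j(\mathcal Lu)\to0$, while $\limsup\|\mathcal L(u_j-u)\|\le2\varkappa$ by (19). This is a contradiction.

*Step 4: the functional representing $\Delta$.* Write $\omega=(y,x)$ and $\omega'=(y',x')$, and put $\kappa(y,x)=\langle m_y,\delta_x\rangle$. There is a bounded functional $\beta_0$ with
$$\beta_0(U_{y,x})=\kappa(y',x')\kappa(y,x)-\kappa(y,x')\kappa(y',x).$$

Indeed, the first term is the pairing of $U_{y,x}$ with a smooth compactly supported density on the diagonal of $\mathbb R^{1+d}\times\mathbb R^{1+d}$. The second is its pairing with $\chi_0\delta_{x'}\otimes\chi_0m_{y'}$. The conormal vectors of both supports satisfy $|\xi_+|\ge|\xi_-|$. So the Fourier transforms of these two densities are bounded, and rapidly decreasing on $\operatorname{supp}(1-\psi)$. Parseval's formula then defines bounded functionals on $\mathcal H$. Mollifying shows that they agree with the transverse intersection pairings.

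By (2), we have $|\beta_0(U_{y,x})|\asymp|\Delta(\omega,\omega')|$.

*Step 5: escape from the sublevel set.* Compose $\beta_0$ successively with the operators (18) along $\omega$. This gives functionals $\beta_j$ that depend only on $\omega_{-j}\dots\omega_j$. Let $U^{(j)}_\omega$ correspond to the past $(\omega_i)_{i\le-j}$ and the future $(\omega_i)_{i\ge j}$. Then
$$C^{-j-1}|\Delta(\omega,\omega')|\le|\beta_j(U^{(j)}_\omega)|\le C^{j+1}|\Delta(\omega,\omega')|,\tag{21}$$
with $C$ independent of $s$. By (17), $\|\beta_j\|\ge c_se^{-C_2j}$, where $C_2$ is also independent of $s$. Now fix $s$ so large that $3\varkappa<e^{-C_2-1}$.

Call a time $j$ *good* if the hypothesis of (20) fails for $\beta_j$. At good times, $\|\beta_{j+1}\|\le C_s\|\beta_j\|$. At other times, $\|\beta_{j+1}\|\le e^{-C_2-1}\|\beta_j\|$. The lower bound on $\|\beta_n\|$ shows that every $\omega$ has at least $cn-C$ good times before $n$.

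By uniform continuity of $U_{y,x}$, there is $j_0$ with the following property. At a good time $j$, some extension of the current cylinder by $j_0$ symbols on each side satisfies $|\beta_j(U^{(j)}_\omega)|\ge\frac\epsilon2\|\beta_j\|$ throughout. On this extension, (21) gives $|\Delta(\omega,\omega')|\ge ce^{-Cj}$. By the Gibbs property, its conditional probability is at least a constant $p_0>0$.

Examine the first good time, then the first good time at least $j_0$ steps later, and so on. These are stopping times, and at least $c'n-C$ of them precede $n$. A point with $|\Delta(\omega,\omega')|<ce^{-Cn}$ must avoid the chosen extension at each of them. Such points have measure at most $(1-p_0)^{c'n-C}$, which proves the proposition. ∎

## 5. Proof of Theorem B

We use the following sum-product estimate.

**Theorem** ([BD, Proposition 3.2]). *For $\delta_0>0$ there are $k\in\mathbb N$ and $\varepsilon_2,C>0$ with the following property. Let $\eta\ge1$, and let $\nu_1,\dots,\nu_k$ be measures on $[1,2]$ of mass at most $1$. Suppose that*
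$$\nu_j\otimes\nu_j\{|z-z'|\le\sigma\}\le2\sigma^{\delta_0}\qquad(\eta^{-1}\le\sigma\le\eta^{-\varepsilon_2}).$$
*Then $\big|\int e^{i\eta z_1\cdots z_k}\,d\nu_1\cdots d\nu_k\big|\le C\eta^{-\varepsilon_2}$.*

We take $\delta_0=\gamma/4$, with $\gamma$ from Proposition 5.

### 5.1. Conditional measures and distortion

In this section $x=(x_1,x_2,\dots)$ is a continuation of a past $y$, and $\nu_y$ is its conditional law under $\mu$. We have $\nu_y[w]\asymp\mu[w]$ when $yw$ is admissible. After conditioning on $w$, the rest of the sequence has law $\nu_{yw}$. If $y,y'$ share their last $n\ge1$ symbols, then $d\nu_y/d\nu_{y'}=1+O(\vartheta^n)$.

Fix a reference continuation for each symbol. This gives a base point and an affine parametrization $\gamma_y$ of the plaque of $y$. Write $\pi(yx)=\gamma_y(t_y(x))$. Since $f$ is affine in these coordinates,
$$|t_y(wx)-t_y(wx')|=e^{-T_y(w)}|t_{yw}(x)-t_{yw}(x')|,\qquad T_y(w)=\sum_{i=1}^{|w|}T(yw_1\dots w_i),$$
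for some function $T$ of the past.

By the chain rule, $T$ is Hölder and cohomologous to $\tau$, through the function $\log|\gamma_y'(t_y(x))|$. Consequently $T_y(w)-T_{y'}(w)=O(\vartheta^n)$ if $y,y'$ share their last $n$ symbols. Since $\Delta$ depends only on the cohomology class of $\tau$, we also have, for $y_0=y_0'$,
$$\Delta(yx,y'x')=T_y(x|_n)-T_{y'}(x|_n)-T_y(x'|_n)+T_{y'}(x'|_n)+O(\vartheta^n).\tag{22}$$

If $|t_y(x)-t_y(x')|\le\sigma$, then $|\Delta(y'x,yx')|\le C\sigma^c$ for every $y'$ with $y_0'=y_0$. Proposition 5 therefore gives $\gamma'>0$ such that, for all $y$ and $x'$,
$$\nu_y\{x:|t_y(x)-t_y(x')|\le\sigma\}\le C\sigma^{\gamma'}.\tag{23}$$

We prove (1) for each $\nu_y$, uniformly in $y$, and then integrate over $y$. Fix $\vartheta$ so that it also controls the variations of $\chi$ and $\partial_u\phi$ on cylinders. Choose $\varepsilon_0>0$ with $e^{2\varepsilon_0}\vartheta<1$, and then $\varepsilon>0$ much smaller than $\varepsilon_0/k$. Put
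$$\bar\tau=\int\tau\,d\mu,\qquad n=\Big\lfloor\frac{\log|\xi|}{(2k+1)\bar\tau+\varepsilon_0}\Big\rfloor.$$
Call a quantity *negligible* if it is $O(e^{-cn})$.

### 5.2. Reduction to exponential sums

Decompose $\nu_y$ over the words $w=a_0b_1a_1\dots b_ka_k$, where each block has length $n$. For each block $a$, fix a past $\hat a$ ending in $a$.

Call a block $v$ *regular* if $|T_{y'}(v)-n\bar\tau|\le\varepsilon n$ for every $y'$ that can precede it. By the exponential large deviation bound for Gibbs measures [K], words containing an irregular block have negligible mass. We discard them.

We also discard each $a_0$ such that $|\partial_u\phi|\le e^{-\varepsilon n}$ at all points $\pi(ya_0x)$. For small $\rho$, their contribution is bounded by the last term of (1). For each remaining $a_0$, let $c(a_0)\ge ce^{-\varepsilon n}$ be a value of $|(\phi\circ\gamma_y)'|$ on its cylinder.

Freeze $\chi$ on each cylinder, replace $\nu_{yw}$ by $\nu_{\hat a_k}$, and apply Cauchy–Schwarz. Up to a negligible error, the squared modulus of the remaining integral is at most
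$$C\sum_w\prod_{j=0}^k\mu[a_j]\prod_{j=1}^k\mu[b_j]\iint\cos\big(|\xi|\,|\phi(ywx)-\phi(ywx')|\big)\,d\nu_{\hat a_k}(x)\,d\nu_{\hat a_k}(x').$$

The mean value theorem and the distortion bounds give
$$|\xi|\,|\phi(ywx)-\phi(ywx')|=\eta\,\zeta_1\cdots\zeta_k+O(e^{2\varepsilon_0n}\vartheta^n),$$
where
$$\zeta_j=e^{2n\bar\tau-T_{\hat a_{j-1}}(b_ja_j)},\qquad\eta=|\xi|\,c(a_0)\,e^{-T_y(a_0)-2kn\bar\tau}\,|t_{\hat a_k}(x)-t_{\hat a_k}(x')|.$$
The error is negligible, $|\log\zeta_j|\le2\varepsilon n$, and $\eta$ does not depend on the $b_j$. By (23), we may discard the pairs with $|t_{\hat a_k}(x)-t_{\hat a_k}(x')|\le e^{-\varepsilon_0n/4}$.

Fix $x,x'$ and all the $a_j$. The blocks $b_j$ now range independently. Split the range of each $b_j$ into $O(n)$ classes, according to its last symbol and the dyadic interval containing $\zeta_j$. Rescale each $\zeta_j$ to $[1,2]$.

The sum over the $b_j$ is then the real part of a sum of $O(n^k)$ integrals of the form in the sum-product theorem. Their frequencies lie in $[e^{\varepsilon_0n/2},e^{2\varepsilon_0n}]$. It remains to check the hypothesis of that theorem outside a negligible set of $(a_0,\dots,a_k)$.

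### 5.3. Non-concentration

Define
$$Q_\sigma(a,a')=\sum_{b,b'}\mu[b]\mu[b']\,\mathbf 1\{|T_{\hat a}(ba')-T_{\hat a}(b'a')|\le\sigma\}.$$
The sum is over blocks $b,b'$ with the same last symbol such that $aba'$ and $ab'a'$ are admissible.

Let $\sigma\ge e^{-2\varepsilon_0n}$. By Cauchy–Schwarz in $(b,b')$, the square of $\sum_{a'}\mu[a']Q_\sigma(a,a')$ is at most the total weight of the quadruples $(b,b',a',a'')$ for which the inequality holds with both $a'$ and $a''$.

Take such a quadruple. Let $\omega,\omega'$ lie in the cylinders $ba'$ and $b'a''$, placed so that $b$ and $b'$ end at time $0$. By (22), $|\Delta(\omega,\omega')|\le2\sigma+C\vartheta^n\le C\sigma$. Proposition 5 and the Gibbs property now give
$$\sum_{a,a'}\mu[a]\mu[a']\,Q_\sigma(a,a')\le C\sigma^{\gamma/2}.$$

Apply Markov's inequality for each dyadic $\sigma\in[e^{-2\varepsilon_0n},2e^{-\varepsilon_0\varepsilon_2n/2}]$. Outside a negligible set of $(a_0,\dots,a_k)$, we get $Q_\sigma(a_{j-1},a_j)\le\sigma^{\gamma/4}$ for all these $\sigma$ and all $j$. This implies the hypothesis of the sum-product theorem.

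The sum over the $b_j$ is therefore $O(n^ke^{-\varepsilon_0\varepsilon_2n/2})$. Since $n\asymp\log|\xi|$, this proves (1) and Theorem B. ∎

## 6. Attractors and Anosov diffeomorphisms

### Proof of Theorem A

Take a small rectangle $R$ with $\Delta(R)\ne0$. An attractor contains its unstable leaves. So we can cut $R$ along stable leaves into at most $C^N$ rectangles whose first $2N$ iterates remain small. By additivity, one of them has $|\Delta|\ge C^{-N}|\Delta(R)|$. Its $N$-th iterate has diameter $O(\vartheta^N)$. Thus $\Delta$ has finite order, and Theorem B applies.

For the second assertion, suppose that $\Delta=0$ near the diagonal. On each element of a fine Markov partition, choose a base point $o$ and put
$$U(p)=\sum_{j\ge1}\big(\tau(f^{-j}[p,o])-\tau(f^{-j}o)\big)-\sum_{j\ge0}\big(\tau(f^jp)-\tau(f^j[p,o])\big).$$
Since $\Delta=0$,
$$U(p)-U(p')=\begin{cases}-\sum_{j\ge0}\big(\tau(f^jp)-\tau(f^jp')\big),&p'\in W^s_{loc}(p),\\[2pt]\ \ \ \sum_{j\ge1}\big(\tau(f^{-j}p)-\tau(f^{-j}p')\big),&p'\in W^u_{loc}(p).\end{cases}\tag{24}$$
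It follows that $\tau-U\circ f+U$, viewed on $\Sigma$, depends only on $(\omega_0,\omega_1)$. So it takes finitely many values.

Because $\pi$ is bounded-to-one, a bounded repetition of each periodic orbit lifts to a periodic orbit in $\Sigma$. Hence the sums of $\tau$ over periodic orbits lie in a finitely generated subgroup of $\mathbb R$. The multipliers then lie in a finitely generated subgroup of $\mathbb R^\times$, and (NL) fails. ∎

### Proof of Corollary C

By the Franks–Newhouse theorem, there is a homeomorphism $h$ with $hf=Ah$, where $A$ is a hyperbolic toral automorphism. The map $h$ is bi-Hölder, and $A$ has a single expanding eigenvalue $\Theta$.

*Part 1.* Suppose that $\Delta=0$ near the diagonal. Transfer $\tau$ by $h$ and lift it to $\mathbb R^{1+d}$, where the product structure is global. By subdivision, $\Delta$ vanishes on all rectangles.

Define $U$ as above, globally, with $o=0$. By (24), $\tau-U\circ A+U$ is constant. Also by (24), for each $\mathbf n\in\mathbb Z^{1+d}$ the difference $U(\cdot+\mathbf n)-U$ is a constant $c(\mathbf n)$. The homomorphism $c$ satisfies $c\circ A=c$, so $c=0$.

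Thus $U$ is periodic, and $\tau$ is cohomologous to a constant. All periodic unstable exponents are then equal, contrary to the hypothesis. So Theorem A applies.

*Part 2.* By Livšic's theorem, $\tau=\bar\tau+u\circ f-u$, where $\bar\tau$ is constant and $u$ is Hölder. The function $u$ satisfies the second formula in (24), so it is uniformly smooth along unstable leaves. The map $f$ multiplies the unstable length $ds'=e^{-u}ds$ by $e^{\bar\tau}$.

Let $\ell\neq0$ be a linear form with $\ell A=\Theta\ell$. The function $\phi=\ell\circ h$ is defined locally, up to additive constants. It is constant on stable leaves and strictly monotone on unstable leaves. The map $f$ multiplies its increments by $\Theta$.

By compactness, the increments of $\phi$ on unstable arcs of length at least $1$ are comparable to their lengths. Iterating gives $e^{\bar\tau}=|\Theta|$, and then the same comparison holds on all arcs. So $|d\phi/ds'|$ exists almost everywhere on each leaf and is $f$-invariant.

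By ergodicity of the SRB measure, this derivative equals a fixed positive constant almost everywhere on a dense set of plaques. By continuity of $\phi$, it equals that constant on every plaque. Journé's lemma [J] says that a function that is uniformly smooth along two transverse foliations with uniformly smooth leaves is smooth. Hence $\phi\in C^\infty$ and $\partial_u\phi\ne0$.

We finish with Erdős's argument for Pisot numbers. If $\mu$ is not the measure of maximal entropy, then $h_*\mu$ is not Lebesgue measure. So it has a nonzero Fourier coefficient at some $\mathbf n\ne0$. By invariance, it has the same coefficient at
$$(A^T)^j\mathbf n=b\,\Theta^j\ell+o(1).$$
Here $b\ne0$, since nonzero integer vectors cannot tend to $0$.

Take a fine smooth partition of unity $(\chi_i)$. Let $\phi_i\in C^\infty$ agree near $\operatorname{supp}\chi_i$ with $\ell$ composed with a local lift of $h$. Then
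$$\sum_i\int e^{2\pi ib\Theta^j\phi_i}\chi_i\,d\mu$$
has a nonzero limit as $j\to\infty$. So one of its terms does not tend to $0$. ∎

### Proof of Corollary D

*Part 1.* Take a fine smooth partition of unity. For each unit vector $v$ and each patch, the phase $p\mapsto v\cdot p$ has derivative uniformly bounded below on that patch along $E^u$ or along $E^s$. Apply Corollary C to $f$ or to $f^{-1}$, which have the same equilibrium states.

*Part 2.* Each unstable leaf is analytic and dense in $\Lambda$, so it lies in no hyperplane. Hence $v\cdot\gamma_p'$ has no zero of infinite order for any unit vector $v$. By compactness, there are $m$ and $c>0$ such that
$$\max_{1\le i\le m}|v\cdot\gamma_p^{(i)}(t)|\ge c\qquad(p\in\Lambda,\ |t|\le1,\ |v|=1).$$
So on each plaque, the set $\{|v\cdot\gamma_p'|\le\sigma\}$ is covered by boundedly many intervals of length $C\sigma^{1/m}$. By (23), the last term of (1) for $\phi(p)=v\cdot p$ and $\chi=1$ is polynomially small, uniformly in $v$. ∎
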